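\documentclass[letterpaper,11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=black]{hyperref}

\DeclareMathOperator{\tr}{tr}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\eps}{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\title{A Promise Gap for Random Quantum Satisfiability}
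\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Laumann, Moessner, Scardicchio and Sondhi conjectured that the ground state energy of random quantum $k$-SAT is extensive in the unsatisfiable phase. We prove this for large $k$, at all clause densities outside a window of relative width $o(1)$. Above density $(1+\eps)2^k/(ek^2)$, every state has at least a constant fraction of the energy of the maximally mixed state. The constant $1/e$ is sharp, and the clauses may come from any $2$-design, such as the stabilizer states. We end with some open problems.
\end{abstract}

\maketitle

\section{Introduction}

An instance of \emph{quantum $k$-SAT} on $n$ qubits is a Hamiltonian
\[
H=\Pi_1+\cdots+\Pi_m
\]
on $(\CC^2)^{\otimes n}$. Each \emph{clause} $\Pi_i$ acts as a rank one projector $|c_i\rangle\langle c_i|$ on $k$ of the qubits, and as the identity on the others. The smallest eigenvalue $E_0(H)$ is the \emph{ground state energy}, and the instance is \emph{satisfiable} if $E_0(H)=0$.

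A classical formula that is not satisfiable has energy at least $1$. In the quantum case the energy can be positive and arbitrarily small. The decision problem, introduced by Bravyi~\cite{Bra}, therefore comes with a \emph{promise}: either $E_0(H)=0$ or $E_0(H)\ge 1/\mathrm{poly}(n)$. With this promise it is $\mathrm{QMA}_1$-complete for $k\ge3$~\cite{Bra,GN}. This paper asks whether random instances keep the promise.

\begin{definition}\label{def:model}
Let $N=2^k$. A probability measure $\mu$ on the unit vectors of $(\CC^2)^{\otimes k}$ is a $2$-\textbf{design} if
\begin{equation}\label{eq:design}
\EE_{c\sim\mu}\big(|c\rangle\langle c|\big)^{\otimes2}=\frac{1+\mathrm{Swap}}{N(N+1)}.
\end{equation}
A \textbf{random clause} is the projector $|c\rangle\langle c|$, with $c\sim\mu$, placed on a uniformly random ordered $k$-tuple of distinct qubits. We write $H_{n,m}$ for a sum of $m$ independent random clauses. The instance has \textbf{density} $\alpha$ if $m=\lfloor\alpha n\rfloor$.
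\end{definition}

The standard model takes $\mu$ to be the Haar measure. The uniform measure on stabilizer states is another $2$-design~\cite{KG}, and its instances have finite descriptions. Throughout, $k$ and $\alpha$ are fixed as $n\to\infty$.

\subsection{Random Instances and the Promise}

Laumann, Moessner, Scardicchio and Sondhi~\cite{LMSS} introduced the Haar model. They conjectured, on physical grounds, that $E_0$ is \emph{extensive}, meaning of order $n$, throughout the unsatisfiable phase. Random instances would then keep the promise with a linear gap. For $k=2$ they argued for a nearly extensive bound by packing small unsatisfiable subgraphs, and they noted that no such subgraphs were available for $k\ge3$. The same expectation is recorded in~\cite{LLMSS,HLLMS}.

Most rigorous work has concerned the kernel of $H$. On the satisfiable side, Laumann et al.~\cite{LLMSS} showed that a solution exists whenever the clauses can be matched to distinct qubits. Ambainis, Kempe and Sattath~\cite{AKS} combined this with their quantum Lov\'asz local lemma to prove satisfiability for $\alpha\le 2^k/(12ek^2)$. Sattath et al.~\cite{SMLM} sharpened the local lemma to Shearer's criterion, and He et al.~\cite{HLSZ} proved that this criterion is tight when the local dimensions may be chosen large.

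On the unsatisfiable side, Bravyi, Moore and Russell~\cite{BMR} showed that the kernel is trivial above density about $0.574\cdot2^k$. Recently Ravelomanana~\cite{Rav} lowered this to $O(2^k/k)$. These are bounds on generic ranks, and a rank does not control the size of the smallest eigenvalue.

Less is known about the energy. The matrix Chernoff inequality~\cite{Tro} shows that it is extensive for $\alpha>2^k\ln2$. For $k=3$, Chan and Xu~\cite{CX} obtain strong refutations at constant density. In the related dense Gaussian models, Basu, Kothari and Midha~\cite{BKM} bound the spectral edge by means of twisted bosons, and Bandeira et al.~\cite{BKNPW} develop a general Fock space approach to such bounds.

\subsection{A Linear Gap}

The maximally mixed state has energy $m2^{-k}$, so $0\le E_0(H_{n,m})\le m2^{-k}$. Our \textbf{main results} locate the density at which $E_0$ passes from the first of these bounds to the order of the second.

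\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ there are $\gamma>0$ and $k_0$ such that the following hold for all $k\ge k_0$ and every $2$-design, with $m=\lfloor\alpha n\rfloor$.
\begin{enumerate}
\item If $\alpha\ge(1+\eps)\dfrac{2^k}{ek^2}$, then $E_0(H_{n,m})\ge\gamma\, m2^{-k}$ with probability $1-e^{-\Omega(n)}$.
\item If $\alpha\le(1-\eps)\dfrac{2^k}{ek^2}$, then $E_0(H_{n,m})=0$ with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

Thus the conjecture of~\cite{LMSS} holds outside a window of densities whose relative width tends to zero as $k\to\infty$. We do not settle it inside that window or for small $k$. The substance of the theorem is part (1). It gives extensive energy at densities smaller, by a factor of order $k$, than those at which~\cite{Rav} gives nonzero energy. Part (2), which shows that $1/e$ is sharp, refines the argument of~\cite{AKS}.

At a large constant multiple of the same density, the maximally mixed state is already almost optimal.

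\begin{theorem}\label{thm:dense}
For every $\eps\in(0,1)$ there are $C_0$ and $k_0$ such that, for all $k\ge k_0$, every $2$-design and every $\alpha\ge C_02^k/k^2$, we have $E_0(H_{n,m})\ge(1-\eps)m2^{-k}$ with probability $1-e^{-\Omega(n)}$.
\end{theorem}

\begin{example}
The hypothesis on $\mu$ cannot be weakened to a condition on first moments. The uniform measure on computational basis states has the same first moment as the Haar measure. It gives classical random $k$-SAT, which is satisfiable up to density $(1-o(1))2^k\ln2$~\cite{AP}.
\end{example}

In Section~\ref{sec:Psi} we treat the instance as a variable and differentiate the Gibbs state with respect to it. Low energy then becomes an approximate eigenvector equation for certain annihilation operators. Section~\ref{sec:omega} passes to the limit $n\to\infty$, where the relevant information is carried by one symmetric $k$-linear form $\Gamma$. Section~\ref{sec:Gamma} bounds $\Gamma$ from above, using the anticommutation of Pauli matrices. Section~\ref{sec:recursion} shows that at low energy $\Gamma$ violates this bound as soon as the recursion $x\mapsto Ce^x$ diverges, where $C\approx\alpha k^2/2^k$. The main results are deduced in Section~\ref{sec:main}, and Section~\ref{sec:open} lists open problems.

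\subsection{Notation}

Let $\cP=\{I,X,Y,Z\}$ be the set of Pauli matrices. For $u,u'\in\cP$, the sign $\chi(u,u')=\pm1$ is defined by $uu'=\chi(u,u')u'u$. Boldface letters denote tuples: $\uu\in\cP^k$, $\vv\in[n]^k$ and $\II=(I,\dots,I)$. If the entries of $\vv$ are distinct, then $\sigma_{\vv,\uu}$ is the operator that applies $u_j$ to qubit $v_j$ for each $j$. The symbols $\EE_u$, $\EE_\uu$, $\EE_v$, $\EE_\vv$ denote uniform averages over $\cP$, $\cP^k$, $[n]$, $[n]^k$. Inner products are linear in the second argument, and they are allowed to be semidefinite.

\section{Tools}\label{sec:tools}

\subsection{Poisson Processes}

Let $\eta$ be a Poisson process with finite intensity measure $\lambda$, and let $\cM$ be a finite-dimensional Hilbert space. For a function $F$ of $\eta$ with values in $\cM$, and a bounded real function $g$, put
\[
D_xF(\eta)=F(\eta+x)-F(\eta),\qquad \partial_gF=\int g(x)\,D_xF\,\lambda(dx).
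\]
Here $\eta+x$ is $\eta$ with one more point at $x$.

\begin{proposition}[{\cite{LP11}, \cite[Chapters 4 and 18]{LP17}}]\label{prop:poisson}
\leavevmode
\begin{enumerate}
\item (Mecke equation.) For measurable $f\ge0$, we have $\EE\sum_{x\in\eta}f(x,\eta)=\int\EE f(x,\eta+x)\,\lambda(dx)$.
\item There is a subspace of $L^2(\eta;\cM)$ that contains all bounded functions and is preserved by all $\partial_g$ and $\partial_g^*$. On it, $[\partial_g,\partial_{g'}]=0$ and $[\partial_g,\partial_{g'}^*]=\int gg'\,d\lambda$.
\end{enumerate}
\end{proposition}

Part (2) is the Fock space representation. The map $F\mapsto(r!^{-1/2}\,\EE D_{x_1}\cdots D_{x_r}F)_{r\ge0}$ identifies $L^2(\eta;\cM)$ with the symmetric Fock space over $L^2(\lambda)$, tensored with $\cM$, and it turns $\partial_g$ into an annihilation operator. The subspace consists of the vectors in which the particle number has all moments finite. It contains every bounded $F$, because the $r$th factorial moment is $\int\|D_{x_1}\cdots D_{x_r}F\|^2d\lambda^r$.

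We also need the following standard solution of a moment problem (cf.~\cite{BM}). A proof is included in Appendix~\ref{sec:appendix}.

\begin{proposition}\label{prop:moments}
Let $\fB$ be a commutative unital complex $*$-algebra with a countable generating set $\{X_i\}$ closed under $*$. Let $\cL$ be a linear functional with $\cL(1)=1$ and $\cL(p^*p)\ge0$ for all $p$. Suppose there are constants $K_i$ with $|\cL(X_{i_1}\cdots X_{i_r})|\le K_{i_1}\cdots K_{i_r}$ for all $i_1,\dots,i_r$. Then $\cL$ is integration against a probability measure $\nu$ on a compact metrizable space of $*$-characters of $\fB$, and $\fB$ is dense in $L^2(\nu)$.
\end{proposition}

\subsection{Symmetric Forms}\label{sec:forms}

Let $V$ be an inner product space with a distinguished unit vector $1$. All tensor powers are algebraic. We have an orthogonal decomposition $V^{\otimes j}=\bigoplus_{J\subseteq[j]}V_J$, where $V_J$ has the factor $1^\perp$ in the positions of $J$ and the factor $\CC1$ elsewhere. Elements of $V_J$ have \emph{degree} $|J|$, and $\xi_{(d)}$ denotes the part of a tensor $\xi$ of degree $d$. Let $S$ be the average over all permutations of the factors, and define the seminorm
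\[
\|\xi\|_*^2=\sum_{d}4^d\,\|(S\xi)_{(d)}\|^2 .
\]

Let $\Gamma$ be a bounded symmetric linear form on $V^{\otimes k}$. Its \emph{weight} $w_d$ is the squared norm of its restriction to the tensors of degree $d$. Then $\|\Gamma\|^2=\sum_dw_d$. By symmetry, $w_d$ is shared equally among the spaces $V_J$ with $|J|=d$. Hence
\begin{equation}\label{eq:shares}
\sum_{|J|=d,\ 1\in J}\|\Gamma|_{V_J}\|^2=\frac dk\,w_d,\qquad
\sum_{|J|=d,\ 1\notin J}\|\Gamma|_{V_J}\|^2=\Big(1-\frac dk\Big)w_d .
\end{equation}

\begin{definition}
A vector $\zeta\in V$ is $M$-\textbf{tame} if $|\langle1,\zeta\rangle-1|\le M/k$ and $\|\zeta-1\|^2\le M/k$.
\end{definition}

In a product of tame vectors, symmetrization reduces the effect of one exceptional factor by $\sqrt k$. The proof is in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:tame}
Let $k\ge2$ and $j\in\{k-1,k\}$. If $\zeta_2,\dots,\zeta_j$ are $M$-tame and $\zeta\in V$ is arbitrary, then
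\[
\|\zeta\otimes\zeta_2\otimes\cdots\otimes\zeta_j\|_*\le K_M\big(|\langle1,\zeta\rangle|+k^{-1/2}\|\zeta\|\big),
\]
where $K_M$ depends only on $M$.
\end{lemma}

\section{$\Psi$: The Gibbs state as a function of the instance}\label{sec:Psi}

Fix a constant $C>0$ and an integer $k\ge3$. Until the end of Section~\ref{sec:recursion} we set
\begin{equation}\label{eq:parameters}
\theta=\frac Ck,\qquad \alpha_C=\frac{CN^2}{k^2(N+1)},\qquad\beta=k^3 .
\end{equation}
Note that $\alpha_C\le C2^k/k^2$. Let $\lambda$ be $\alpha_Cn$ times the law of a random clause, and let $\eta$ be a Poisson process with intensity $\lambda$. We write $\Pi_x$ for the projector of a clause $x$, and we put
\[
H(\eta)=\sum_{x\in\eta}\Pi_x,\qquad
\rho_n=\frac{\EE\,E_0(H(\eta))}{\alpha_Cn2^{-k}}\in[0,1],\qquad
\rho=\liminf_{n\to\infty}\rho_n .
\]
Our goal is a lower bound on $\rho$.

Let $\cM$ be the space of $2^n\times2^n$ matrices with the Hilbert--Schmidt inner product. Operators on the qubits act on $\cM$ by left multiplication. The square root of the Gibbs state,
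\[
\Psi(\eta)=e^{-\beta H(\eta)/2}\big/\big(\tr e^{-\beta H(\eta)}\big)^{1/2},
\]
is a unit vector of $\cM$ for every $\eta$. So $\Psi$ is a unit vector of $L^2(\eta;\cM)$.

Suppose that $\vv$ has distinct entries. Let $\EE_{x|\vv}$ denote the average over a random clause conditioned to act on the set of entries of $\vv$. For such a clause $x$, with vector $c$, put $g_{\vv,\uu}(x)=\langle c|\sigma_{\vv,\uu}|c\rangle\in[-1,1]$. For all other clauses put $g_{\vv,\uu}(x)=0$. By the Pauli expansion and~\eqref{eq:design},
\begin{equation}\label{eq:pauli}
N\Pi_x=1+\sum_{\uu\ne\II}g_{\vv,\uu}(x)\sigma_{\vv,\uu},\qquad
\EE_{x|\vv}\Pi_x=\frac1N,\qquad
\EE_{x|\vv}\,g_{\vv,\uu}g_{\vv,\uu'}=\frac{\mathbf 1[\uu=\uu']}{N+1}
\end{equation}
for $x$ acting on $\vv$ and $\uu,\uu'\neq\II$. Define
\[
b(\vv,\uu)=-N^2\,\EE_{x|\vv}\big[g_{\vv,\uu}(x)D_x\big]\qquad(\uu\ne\II).
\]
This operator depends only on the set $\{(v_j,u_j):j\in[k]\}$, which we call its \emph{mode}. The clauses on a given set of qubits have total mass $\alpha_Cn/\binom nk$. So Proposition~\ref{prop:poisson} and~\eqref{eq:pauli} show that different modes are independent bosons, and that for each mode
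\begin{equation}\label{eq:ccr}
[b,b^*]=\frac{N^4\binom nk}{\alpha_Cn(N+1)}=(\kappa+o(1))\,n^{k-1},\qquad \kappa=\frac{4^k}{(k-1)!\,\theta}.
\end{equation}

It is convenient to have the same relations for $\uu=\II$. For each $k$-set of qubits we therefore tensor our space with one auxiliary oscillator, and tensor $\Psi$ with its vacuum. We let $b(\vv,\II)$ be its annihilation operator, normalized by~\eqref{eq:ccr}. The Pauli operators commute with every $b$ and $b^*$. Finally, put
\[
a(\vv,\uu)=\sigma_{\vv,\uu}\,b(\vv,\uu),
\]
and set $a(\vv,\uu)=0$ if $\vv$ has a repeated entry. The operators $a(\vv,\uu)$ are bosons twisted by signs, as in~\cite{Spe,BKM}.

The main result of this section says that if the energy is low, then $\Psi$ is almost fixed by $\EE_\uu a(\vv,\uu)$.

\begin{theorem}\label{thm:Psi}
\leavevmode
\begin{enumerate}
\item If $B$ is a product of $r$ operators $b(\vv,\uu)$, then $\|B\Psi\|\le(2N^2)^r$.
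\item $\EE_{\vv,\uu}\|a(\vv,\uu)\Psi\|^2\le k^3$.
\item $\big(\EE_\vv\|\EE_\uu a(\vv,\uu)\Psi-\Psi\|^2\big)^{1/2}\le\sqrt{\rho_n}+\sqrt{2/(Ck)}+\sqrt{k^3/N}+k/\sqrt n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) holds because $\|D_{x_1}\cdots D_{x_r}\Psi(\eta)\|\le2^r$ and $|g_{\vv,\uu}|\le1$.

For part (2), fix $\eta$ and $x$, and write $H=H(\eta)$. We use, in this order, the bound $\tr e^{-\beta(H+\Pi_x)}\le\tr e^{-\beta H}$, the Golden--Thompson inequality and the Peierls--Bogoliubov inequality (see~\cite{Car}):
\[
\langle\Psi(\eta),\Psi(\eta+x)\rangle
\ge\frac{\tr\big(e^{-\beta H/2}e^{-\beta(H+\Pi_x)/2}\big)}{\tr e^{-\beta H}}
\ge\frac{\tr e^{-\beta H-\beta\Pi_x/2}}{\tr e^{-\beta H}}
\ge e^{-\beta\langle\Psi(\eta),\Pi_x\Psi(\eta)\rangle/2}.
\]
Hence $\|D_x\Psi(\eta)\|^2\le\beta\langle\Psi(\eta),\Pi_x\Psi(\eta)\rangle$, and so
\begin{equation}\label{eq:fisher}
\EE_{x|\vv}\|D_x\Psi\|^2\le\beta/N .
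\end{equation}
Bessel's inequality and~\eqref{eq:pauli} now give
\[
\EE_\uu\|a(\vv,\uu)\Psi\|^2=N^2\sum_{\uu\ne\II}\big\|\EE_{x|\vv}[g_{\vv,\uu}(x)D_x\Psi]\big\|^2\le\frac{N^2}{N+1}\cdot\frac\beta N\le k^3 .
\]

For part (3), the tuples with a repeated entry contribute at most $k/\sqrt n$. For the others,~\eqref{eq:pauli} gives
\begin{equation}\label{eq:eigen}
\EE_\uu a(\vv,\uu)\Psi=-\EE_{x|\vv}\big[(N\Pi_x-1)D_x\Psi\big]
=\Psi-N\,\EE_{x|\vv}\big[\Pi_x\Psi(\eta+x)\big]+\EE_{x|\vv}D_x\Psi .
\end{equation}
The last term has norm at most $\sqrt{k^3/N}$ by~\eqref{eq:fisher}. Every unit vector $F\in\cM$ satisfies $\EE_{x|\vv}\|\Pi_xF\|^2=1/N$. Pairing with $F$ and applying the Cauchy--Schwarz inequality, we obtain
\[
\big\|N\,\EE_{x|\vv}[\Pi_x\Psi(\eta+x)]\big\|^2\le N\,\EE_{x|\vv}\|\Pi_x\Psi(\eta+x)\|^2 .
\]
By the Mecke equation, the average of the right side over $\eta$ and over tuples $\vv$ with distinct entries is $\frac{N}{\alpha_Cn}\EE\langle\Psi(\eta),H(\eta)\Psi(\eta)\rangle$. The Gibbs state minimizes the free energy and has entropy at most $n\ln2$, so its energy is at most $E_0+n\ln2/\beta$. The average is therefore at most $\rho_n+N\ln2/(\alpha_C\beta)\le\rho_n+2/(Ck)$.
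\end{proof}

\section{$\omega$: The limit $n\to\infty$}\label{sec:omega}

We now describe how $\Psi$ looks from a typical qubit. We will test it against operators indexed by trees of clauses rooted at that qubit.

Define \emph{symbols} and \emph{monomials} recursively. A monomial is a finite word in symbols and their formal adjoints, and the empty word is $1$. For each $\uu\in\cP^k$ and all monomials $M_2,\dots,M_k$ there is a symbol $A[\uu;M_2,\dots,M_k]$. Let $\fA$ be the unital $*$-algebra that has the monomials as a basis. This basis is countable. We extend the symbols multilinearly to arguments in $\fA$. For each qubit $v$, a unital $*$-homomorphism $B\mapsto B_v$ from $\fA$ to operators is defined recursively by
\begin{equation}\label{eq:realization}
A[\uu;M_2,\dots,M_k]_{v}=\EE_{v_2,\dots,v_k}\ a\big((v,v_2,\dots,v_k),\uu\big)^*\,(M_2)_{v_2}\cdots(M_k)_{v_k}.
\end{equation}

Let $\cG$ be the space of functions $\cP\to\fA$. It contains $\fA$ as the constant functions. For $u\in\cP$, define a linear map $A_u:\cG^{\otimes(k-1)}\to\fA$ by
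\[
A_u(\zeta_2\otimes\cdots\otimes\zeta_k)=\EE_{u_2,\dots,u_k}\,A\big[(u,u_2,\dots,u_k);\zeta_2(u_2),\dots,\zeta_k(u_k)\big].
\]

A \emph{state} on $\fA$ is a linear functional $\omega$ with $\omega(1)=1$ and $\omega(B^*B)\ge0$ for all $B$. It defines an inner product $\langle\zeta,\zeta'\rangle=\EE_u\,\omega(\zeta(u)^*\zeta'(u))$ on $\cG$, for which $1$ is a unit vector. We write $\omega(\zeta)=\langle1,\zeta\rangle$ for $\zeta\in\cG$. A state also defines a linear form on $\cG^{\otimes k}$ by
\begin{equation}\label{eq:Gamma}
\Gamma(\zeta\otimes\xi)=\EE_u\,\omega\big(A_u(\xi)\,\zeta(u)\big)\qquad(\zeta\in\cG,\ \xi\in\cG^{\otimes(k-1)}).
\end{equation}

\begin{definition}
A state $\omega$ is $\delta$-\textbf{admissible} if the following properties hold for all $u,u'\in\cP$ and $\xi,\xi'\in\cG^{\otimes(k-1)}$.
\begin{itemize}
\item[\textbf{P1}] $\Gamma$ is symmetric in its $k$ arguments.
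\item[\textbf{P2}] $\omega\big(A_u(\xi)A_{u'}(\xi')\big)=\chi(u,u')\,\omega\big(A_{u'}(\xi')A_u(\xi)\big)$.
\item[\textbf{P3}] $\omega\big(A_u(\xi)^*A_{u'}(\xi')\big)=\chi(u,u')\,\omega\big(A_{u'}(\xi')A_u(\xi)^*\big)+\frac4\theta\mathbf 1[u=u']\,\langle\xi,S\xi'\rangle$.
\item[\textbf{P4}] $\|\Gamma\|^2\le k^4$.
\item[\textbf{P5}] $|\Gamma(B)-\omega^{\otimes k}(B)|\le\delta\|B\|$ for all $B\in\fA^{\otimes k}$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:limit}
There is a $\delta$-admissible state with $\delta\le\sqrt\rho+Kk^{-1/2}$, where $K$ depends only on $C$.
\end{theorem}

Before proving the theorem, we determine which terms of a Wick expansion survive as $n\to\infty$. In this section $k$ is fixed.

A \emph{forest} is a finite $k$-uniform hypergraph whose vertex--edge incidence graph has no cycle. A \emph{forest word} $T$ is a forest with three additional data: an element of $\cP$ at each incidence, a linear order on the edges, and a designation of each edge as an annihilator or a creator. A labelling of the vertices by $[n]$ turns each edge into an operator $a(\vv,\uu)$ or $a(\vv,\uu)^*$. Let $\langle T\rangle$ be the expectation in $\Psi$ of the ordered product of these operators, averaged over all labellings.

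\begin{example}\label{ex:trees}
Expanding~\eqref{eq:realization} associates a rooted tree to each monomial $M$. With $\overline M=\EE_vM_v$, the number $\langle\Psi,\overline{M_1}\cdots\overline{M_r}\Psi\rangle$ equals $\langle T\rangle$ for a forest word with $r$ components. In these words, every creator stands to the left of all its descendants, and every annihilator stands to the right of all its descendants.
\end{example}

A \emph{gluing} of $T$ is a set of disjoint pairs of edges, together with a bijection between the vertices of the two edges in each pair. Each pair must consist of an annihilator and a creator somewhere to its right, and each bijection must preserve the elements of $\cP$. Identifying the paired edges and vertices gives a hypergraph $T'$. We discard gluings in which two vertices of one edge become identified. A gluing is \emph{leading} if $T'$ is a forest with as many components as $T$.

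\begin{lemma}\label{lem:wick}
\leavevmode
\begin{enumerate}
\item For every forest word,
\begin{equation}\label{eq:wick}
\langle T\rangle=\sum_{\text{\rm leading gluings}}\kappa^{\#\text{\rm pairs}}\ \EE_\varphi\langle\Psi,\sigma_\varphi B_\varphi\Psi\rangle+o(1).
\end{equation}
Here $\varphi$ is a uniform injective labelling of the vertices of $T'$, $\sigma_\varphi$ is the ordered product of the Pauli operators of all edges of $T$, and $B_\varphi$ is the product of the operators $b^*$ and $b$ of the unpaired edges, with creators on the left. Each expectation in~\eqref{eq:wick} has modulus at most $(2N^2)^{\#\text{\rm edges of }T}$.
\item If a leading gluing pairs two edges, then they lie in one component of $T$, and some two consecutive edges on the path joining them are paired with each other.
\end{enumerate}
\end{lemma}

\begin{proof}
For a fixed labelling, move all Pauli operators to the left and apply Wick's theorem to the remaining word in $b$ and $b^*$. A contraction is nonzero exactly when the two modes agree. This writes $\langle T\rangle$ as a sum over gluings, in which each gluing involves only those labellings that factor through $T'$. The normally ordered expectations obey the stated bound by Theorem~\ref{thm:Psi}(1).

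Let $V,E$ and $V',E'$ be the numbers of vertices and edges of $T$ and $T'$. A random labelling factors through $T'$ with probability $n^{V'-V}$. Each of the $E-E'$ pairs contributes the factor~\eqref{eq:ccr}. The total exponent of $n$ is thus
\[
\big(V'-(k-1)E'\big)-\big(V-(k-1)E\big).
\]
The two brackets are the Euler characteristics of the incidence graphs. The Euler characteristic of a graph is at most its number of components, with equality exactly when it has no cycle. Gluing does not increase the number of components. So the exponent is zero for leading gluings and negative for all others. Labellings of $T'$ that are not injective have probability $O(1/n)$. This proves (1).

For (2), a pair joining two components would decrease the number of components. The path between two paired edges maps to a closed walk in the incidence graph of $T'$. That graph has no cycle, so the walk backtracks at some interior node. This node is not an edge, because the vertices of an edge stay distinct. So it is a vertex, and the two edges next to it on the path are paired.
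\end{proof}

In particular, $\langle T\rangle$ changes by $o(1)$ if we change how the edges of different components are interleaved. Indeed, the leading gluings stay the same, and in~\eqref{eq:wick} the Pauli operators of different components act on different qubits.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Pass to a subsequence along which $\rho_n\to\rho$ and all the numbers in Example~\ref{ex:trees} converge. Let $\fB$ be the polynomial algebra in commuting variables $X_M$, one for each monomial, with $X_M^*=X_{M^*}$. Define
\[
\cL(X_{M_1}\cdots X_{M_r})=\lim\,\langle\Psi,\overline{M_1}\cdots\overline{M_r}\,\Psi\rangle .
\]
By the remark above, the limit does not depend on the order of the factors. For $p\in\fB$, let $\widehat p$ be the operator obtained by substituting $\overline M$ for $X_M$, in some fixed order. Then $\cL(p^*p)=\lim\|\widehat p\,\Psi\|^2\ge0$. Leading gluings stay within components, so Lemma~\ref{lem:wick} also gives the product bound required by Proposition~\ref{prop:moments}. We obtain a probability measure $\nu$ on linear functionals $\omega$ on $\fA$, where $\omega(M)$ is the value of $X_M$.

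We have $\omega(1)=1$ almost surely, since $\overline1$ is the identity. For $B\in\fA$ and $p\in\fB$,
\[
\int|p|^2\,\omega(B^*B)\,d\nu=\lim\EE_v\|B_v\widehat p\,\Psi\|^2\ge0 .
\]
Since $\fB$ is dense in $L^2(\nu)$, this gives $\omega(B^*B)\ge0$ almost surely. It suffices to consider the countably many $B$ with coefficients in $\mathbb Q(i)$. So almost every $\omega$ is a state.

\medskip
\emph{Properties \textup{\textbf{P1}--\textbf{P3}} hold almost surely.} By linearity, each property reduces to countably many identities between monomials. It suffices to prove each identity after multiplying by a monomial of $\fB$ and integrating. This extra factor only adds components to the forest words, and these play no role below. By Example~\ref{ex:trees}, an edge is never paired with one of its descendants.

For \textbf{P1}, the relevant word is
\[
\EE_\vv\,a(\vv,\uu)^*(M_2)_{v_2}\cdots(M_k)_{v_k}(M_1)_{v_1}.
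\]
Regard its first edge as the parent of the top edges of all $k$ blocks $M_j$. This edge is a creator in the leftmost position, so it is unpaired. On a path between two blocks, any two consecutive edges are parent and child. By Lemma~\ref{lem:wick}(2), no leading gluing joins two blocks. So the blocks may be reordered without changing the sum in~\eqref{eq:wick}. Since $a(\vv,\uu)$ is invariant under simultaneous permutations of $\vv$ and $\uu$, property \textbf{P1} follows.

For \textbf{P2} and \textbf{P3}, let $A=A[\uu;M_2,\dots,M_k]$ and $A'=A[\uu';M_2',\dots,M_k']$. Each of the words $AA'$, $A'A$, $A^*A'$ and $A'A^*$ consists of two branches, whose top edges meet at the root. By Lemma~\ref{lem:wick}(2), a leading gluing that joins the two branches must pair these top edges. This is possible only in $A^*A'$. In every other leading gluing, the top edges are unpaired and the branches share only the root. Exchanging the branches then multiplies $\sigma_\varphi$ by $\chi(u_1,u_1')$ and changes nothing else in~\eqref{eq:wick}. This proves \textbf{P2} and accounts for the first term of \textbf{P3}.

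Now consider the gluings of $A^*A'$ that pair the top edges. The bijection must fix the root, since otherwise two vertices of one edge are identified. So $u_1=u_1'$, and the bijection is a permutation $\pi$ of $\{2,\dots,k\}$ with $u_j=u'_{\pi(j)}$ for all $j$. The two top edges are adjacent in the word, and their Pauli operators cancel. Glue them, and then delete them along with the root. What remains is a forest word with one component $M_j^*M'_{\pi(j)}$ for each $j$. The remaining pairs form a leading gluing of this word exactly when the original gluing is leading. These gluings therefore contribute
\[
\kappa\,\mathbf 1[u_1=u_1']\sum_\pi\prod_{j=2}^k\mathbf 1[u_j=u'_{\pi(j)}]\ \omega\big(M_j^*M'_{\pi(j)}\big).
\]
Average over $u_2,\dots,u_k$ and $u_2',\dots,u_k'$. Since $\kappa\,(k-1)!\,4^{-(k-1)}=4/\theta$, we obtain the second term of \textbf{P3}.

\medskip
\emph{Properties \textup{\textbf{P4}} and \textup{\textbf{P5}} hold for some $\omega$.} For $\xi=\zeta_1\otimes\cdots\otimes\zeta_k$, put $\xi_{\vv,\uu}=\prod_j\zeta_j(u_j)_{v_j}$, and extend linearly to $\cG^{\otimes k}$. Given finitely many $\xi^i\in\cG^{\otimes k}$ and $p_i\in\fB$, put
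\[
\Xi(\omega)=\sum_ip_i(\omega)\,\xi^i,\qquad F_{\vv,\uu}=\sum_i\xi^i_{\vv,\uu}\,\widehat{p_i}\,\Psi .
\]
The reorderings justified above give
\[
\EE_{\vv,\uu}\|F_{\vv,\uu}\|^2\to\int\|\Xi\|^2d\nu,\qquad
\EE_{\vv,\uu}\langle a(\vv,\uu)\Psi,F_{\vv,\uu}\rangle\to\int\Gamma(\Xi)\,d\nu,
\]
where the norm and $\Gamma$ are those of $\omega$. By Theorem~\ref{thm:Psi}(2),
\begin{equation}\label{eq:bessel}
\int\big(2\operatorname{Re}\Gamma(\Xi)-\|\Xi\|^2\big)\,d\nu\le k^3 .
\end{equation}
By density,~\eqref{eq:bessel} remains true for bounded measurable coefficients $p_i$. List the tensors with coefficients in $\mathbb Q(i)$, starting with $0$. Let $\Xi(\omega)$ maximize the integrand among the first $j$ of them. As $j\to\infty$, the integrand increases to $\|\Gamma\|^2$. Hence $\int\|\Gamma\|^2d\nu\le k^3$.

Let $\Delta$ be the restriction of $\Gamma-\omega^{\otimes k}$ to $\fA^{\otimes k}$. If all $\xi^i$ lie in $\fA^{\otimes k}$, then $F_{\vv,\uu}=F_\vv$ does not depend on $\uu$, and
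\[
\EE_\vv\langle\EE_\uu a(\vv,\uu)\Psi-\Psi,F_\vv\rangle\to\int\Delta(\Xi)\,d\nu .
\]
The same argument, now with Theorem~\ref{thm:Psi}(3), gives $\int\|\Delta\|^2d\nu\le\delta_1^2$, where $\delta_1=\sqrt\rho+\sqrt{2/(Ck)}+\sqrt{k^3/N}$.

By Markov's inequality, \textbf{P4} holds on a set of measure at least $1-1/k$. This set contains a state that satisfies \textbf{P1}--\textbf{P3} and has $\|\Delta\|^2\le\delta_1^2/(1-1/k)$. Since $\rho\le1$, the theorem follows.
\end{proof}

\section{$\Gamma$: An uncertainty principle for one clause}\label{sec:Gamma}

In this section and the next, $\omega$ is a $\delta$-admissible state and $k$ is large in terms of $C$. We use the notation of Section~\ref{sec:forms} with $V=\cG$. Property \textbf{P4} bounds the weights $w_d$ of $\Gamma$ by $k^4$. We show that they obey a bound that does not depend on $k$.

\begin{theorem}\label{thm:weights}
For $k$ large, $w_d\le512(d+1)/C$ for all $d\le\sqrt k$. Consequently $w_d\le(1+512/C)(d+1)^8$ for all $d$.
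\end{theorem}

For $\xi\in\cG^{\otimes(k-1)}$, let $z(\xi)=\Gamma(1\otimes\xi)$, and let $s(\xi)$ be the norm of the form $\zeta\mapsto\Gamma(\zeta\otimes\xi)$ on $1^\perp$. If $s(\xi)$ is small, then all four elements $A_u(\xi)$ behave like the scalar $z(\xi)$. But two of them anticommute, so $z(\xi)$ must be small as well.

\begin{lemma}\label{lem:eigen}
Write $A_u=A_u(\xi)$, $z=z(\xi)$ and $s=s(\xi)$.
\begin{enumerate}
\item $|\omega(A_uB)-z\,\omega(B)|\le2s\|B\|$ for all $B\in\fA$.
\item $\big|\langle A_u,A_{u'}\rangle-\frac4\theta\mathbf 1[u=u']\,\|S\xi\|^2\big|\le(|z|+2s)^2$.
\item If $\|\xi\|\le1$, then $s^2\ge\min\big(|z|^2/81,\ \theta|z|^4/64\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta\in\cG$ take the value $4B$ at $u$ and vanish elsewhere. Then $\Gamma(\zeta\otimes\xi)=\omega(A_uB)$, $\omega(\zeta)=\omega(B)$ and $\|\zeta\|=2\|B\|$. Applying the definition of $s$ to $\zeta-\omega(\zeta)\in1^\perp$ gives (1).

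Taking $B=A_u^*$ in (1) gives $\|A_u^*\|\le|z|+2s$. Hence $|\omega(A_{u'}A_u^*)|\le(|z|+2s)^2$, and (2) follows from \textbf{P3}.

Suppose that $\|\xi\|\le1$. Then (2) gives $\|A_u\|\le|z|+2s+2/\sqrt\theta$. Applying (1) with $B=A_{u'}$, and then for $u'$ with $B=1$, we find
\[
|\omega(A_uA_{u'})-z^2|\le4s|z|+4s^2+4s/\sqrt\theta .
\]
By \textbf{P2}, $\omega(A_XA_Z)+\omega(A_ZA_X)=0$. Therefore $|z|^2\le4s|z|+4s^2+4s/\sqrt\theta$. If $|z|>9s$, the first two terms on the right add up to at most $|z|^2/2$, and so $|z|^2\le8s/\sqrt\theta$. This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
Let $W_r=w_0+\cdots+w_r$, and suppose that $r<k/2$. By~\eqref{eq:shares}, there is a tensor $\xi$ with $\|\xi\|\le1$, supported in degrees at most $r$, such that $|z(\xi)|^2\ge W_r/2$. Again by~\eqref{eq:shares}, every such tensor has $s(\xi)^2\le(r+1)W_{r+1}/k$. Since $k\theta=C$, Lemma~\ref{lem:eigen}(3) gives
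\begin{equation}\label{eq:growth}
W_{r+1}\ge\frac{W_r}{r+1}\,\min\Big(\frac k{162},\ \frac{CW_r}{256}\Big).
\end{equation}
Suppose that $CW_r\ge512(r+1)$ and $r+1\le k/324$. Then~\eqref{eq:growth} gives $W_{r+1}\ge2W_r$, and hence $CW_{r+1}\ge512(r+2)$. If $CW_r\ge512(r+1)$ held for some $r\le\sqrt k$, we could iterate this step and obtain
\[
\|\Gamma\|^2\ge2^{k/324-\sqrt k-1}\cdot512/C .
\]
For large $k$ this contradicts \textbf{P4}, which proves the first claim. For $d>\sqrt k$ we have $w_d\le k^4\le d^8$.
\end{proof}

\begin{corollary}\label{cor:bounds}
For $k$ large and all $\xi\in\cG^{\otimes(k-1)}$,
\[
|z(\xi)|\le K\|\xi\|_*,\qquad s(\xi)\le Kk^{-1/2}\|\xi\|_*,\qquad\|A_u(\xi)\|\le Kk^{1/2}\|\xi\|_*,
\]
where $K$ depends only on $C$.
\end{corollary}

\begin{proof}
By \textbf{P1}, replacing $\xi$ by $S\xi$ changes neither $z$ nor $s$. The Cauchy--Schwarz inequality and~\eqref{eq:shares} give
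\[
|z(\xi)|^2\le\|\xi\|_*^2\sum_d4^{-d}w_d,\qquad
s(\xi)^2\le\frac{\|\xi\|_*^2}k\sum_d4^{-d}(d+1)w_{d+1}.
\]
Both sums are bounded by Theorem~\ref{thm:weights}. The third bound now follows from Lemma~\ref{lem:eigen}(2).
\end{proof}

\section{$\Phi_\ell$, $R_\ell$: The constant $1/e$}\label{sec:recursion}

So far we have not used \textbf{P5}. Testing it on the single tensor $1^{\otimes k}$ gives
\begin{equation}\label{eq:largeC}
\delta\ge1-\sqrt{w_0}\ge1-\sqrt{512/C}.
\end{equation}
This suffices when $C$ is large. To reach every $C>1/e$ we need better test vectors.

\begin{theorem}\label{thm:delta}
For every $C>1/e$ there is $\delta_0>0$ such that, for all large $k$, every $\delta$-admissible state has $\delta\ge\delta_0$.
\end{theorem}

We may assume that $\delta\le1$. In this section, implied constants depend only on $C$ and on the level $\ell$. Define
\[
x_0=0,\qquad x_{\ell+1}=Ce^{x_\ell}.
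\]
Since $x_1=C$ and $Ce^x\ge eCx$, we have $x_\ell\to\infty$ when $C>1/e$.

We will construct two sequences, $R_\ell\in\fA$ and $\Phi_\ell\in\cG$. Property \textbf{P5} tells us the value of $\Gamma$ on powers of $R_\ell$, while $\Phi_\ell$ has small norm. The two are chosen so that $\Gamma$ can barely distinguish them.

Define functions on $\cP$ and $\cP\times\cP$ by
\[
t(u)=\tfrac43\,\mathbf 1[u\ne I],\qquad h(u)=t(u)-1,\qquad f(u,u')=\chi(u,u')\,t(u)+h(u').
\]
We have $\EE_uh(u)=0$, $\EE_ut(u)^2=4/3$ and $\EE_uh(u)^2=1/3$. Also, $\EE_u\chi(u,u')t(u)$ equals $1$ for $u'=I$ and $-1/3$ otherwise, so it equals $-h(u')$. It follows that
\begin{equation}\label{eq:f}
\EE_uf(u,u')=0\ \text{ for every }u',\qquad\EE_{u,u'}f(u,u')^2=\tfrac43-\tfrac23+\tfrac13=1 .
\end{equation}

\begin{definition}
Let $\Phi_0=R_0=1$. Given $\Phi_\ell$, put $\xi_\ell=\Phi_\ell^{\otimes(k-1)}$ and $z_\ell=z(\xi_\ell)$, and define
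\begin{align*}
\Phi_{\ell+1}(u)&=1+\theta\,\big(\EE_{u'}f(u,u')A_{u'}(\xi_\ell)-z_\ell\,h(u)\big),\\
R_{\ell+1}&=1+\theta\,\big(\EE_{u'}h(u')A_{u'}(\xi_\ell)+z_\ell\big).
\end{align*}
\end{definition}

Subtracting the two formulas gives
\begin{equation}\label{eq:difference}
\Phi_{\ell+1}(u)-R_{\ell+1}=\theta\,t(u)\,\big(\EE_{u'}\chi(u,u')A_{u'}(\xi_\ell)-z_\ell\big).
\end{equation}
We first compute the sizes of these vectors.

\begin{lemma}\label{lem:sizes}
For each $\ell$, the vectors $\Phi_\ell$ and $R_\ell$ are $O(1)$-tame, $z_\ell=O(1)$, and
\[
\omega(\Phi_\ell)=1,\qquad k\|\Phi_\ell-1\|^2=x_\ell+O(k^{-1}),\qquad
\omega(R_{\ell+1})=1+\theta\big(z_\ell+O(k^{-1/2})\big).
\]
\end{lemma}

\begin{proof}
The claims about $\Phi_0$ and $R_0$ are clear. Assume the claims about $\Phi_\ell$. Then $S\xi_\ell=\xi_\ell$, and
\[
\|\xi_\ell\|^2=\big(1+\|\Phi_\ell-1\|^2\big)^{k-1}=e^{x_\ell}+O(k^{-1}).
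\]
Lemma~\ref{lem:tame} gives $\|\xi_\ell\|_*=O(1)$. By Corollary~\ref{cor:bounds}, $z_\ell=O(1)$ and $s(\xi_\ell)=O(k^{-1/2})$. Lemma~\ref{lem:eigen} now gives
\begin{equation}\label{eq:twofacts}
\omega(A_u(\xi_\ell))=z_\ell+O(k^{-1/2}),\qquad
\big\|\EE_uq(u)A_u(\xi_\ell)\big\|^2=\frac{\|\xi_\ell\|^2}\theta\,\EE_uq(u)^2+O(1)
\end{equation}
for every function $q:\cP\to[-2,2]$.

Since $h$ has mean zero,~\eqref{eq:twofacts} gives the formula for $\omega(R_{\ell+1})$, and also $\|R_{\ell+1}-1\|^2=O(k^{-1})$. The first identity in~\eqref{eq:f}, with $\EE_uh(u)=0$, gives $\omega(\Phi_{\ell+1})=1$. The second identity, with~\eqref{eq:twofacts}, gives
\[
\|\Phi_{\ell+1}-1\|^2=\theta^2\big(\theta^{-1}\|\xi_\ell\|^2+O(1)\big)=\frac{Ce^{x_\ell}+O(k^{-1})}k .
\]
These estimates include the tameness of $\Phi_{\ell+1}$ and $R_{\ell+1}$.
\end{proof}

Next we show that $\Phi_\ell$ can be replaced by $R_\ell$. The replacement must be made in $k-1$ arguments, so we need an error of $O(\delta/k)$ in each.

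\begin{lemma}\label{lem:replace}
For each $\ell$, the following hold for all $\xi\in\cG^{\otimes(k-1)}$ and all $B\in\fA$.
\begin{enumerate}
\item $\big|\Gamma\big((\Phi_\ell-R_\ell)\otimes\xi\big)\big|\le O(\delta/k)\,\|\xi\|_*$.
\item $\big|\Gamma(B\otimes\xi_\ell)-\omega(B)\,\omega(R_\ell)^{k-1}\big|\le O(\delta)\,\big(|\omega(B)|+k^{-1/2}\|B\|\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is trivial for $\ell=0$. We show that (1) implies (2) at the same level, and that (2) implies (1) at the next level.

Assume (1), and let $Q=|\omega(B)|+k^{-1/2}\|B\|$. Replacing the factors one at a time and using \textbf{P1}, we get
\[
\Gamma(B\otimes\xi_\ell)-\Gamma\big(B\otimes R_\ell^{\otimes(k-1)}\big)
=\sum_{i=0}^{k-2}\Gamma\big((\Phi_\ell-R_\ell)\otimes B\otimes\Phi_\ell^{\otimes i}\otimes R_\ell^{\otimes(k-2-i)}\big).
\]
Each term on the right is $O(\delta Q/k)$, by (1) and Lemmas~\ref{lem:tame} and~\ref{lem:sizes}. Both $\Gamma$ and $\omega^{\otimes k}$ are symmetric, so \textbf{P5} and Lemma~\ref{lem:tame} give
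\[
\big|\Gamma\big(B\otimes R_\ell^{\otimes(k-1)}\big)-\omega(B)\,\omega(R_\ell)^{k-1}\big|
\le\delta\,\big\|S\big(B\otimes R_\ell^{\otimes(k-1)}\big)\big\|=O(\delta Q).
\]
This proves (2).

Now assume (2). Given $\xi$, put $B=\EE_ut(u)A_u(\xi)\in\fA$. We calculate
\begin{align*}
\Gamma\big((\Phi_{\ell+1}-R_{\ell+1})\otimes\xi\big)
&=\theta\,\EE_{u,u'}\,t(u)\chi(u,u')\,\omega\big(A_u(\xi)A_{u'}(\xi_\ell)\big)-\theta z_\ell\,\omega(B)\tag{by \eqref{eq:Gamma}, \eqref{eq:difference}}\\
&=\theta\,\EE_{u'}\,\omega\big(A_{u'}(\xi_\ell)B\big)-\theta z_\ell\,\omega(B)\tag{by \textbf{P2}}\\
&=\theta\,\Gamma\big((B-\omega(B))\otimes\xi_\ell\big).\tag{by \eqref{eq:Gamma}}
\end{align*}
The element $B-\omega(B)$ lies in $1^\perp$, and its norm is $O(k^{1/2})\|\xi\|_*$ by Corollary~\ref{cor:bounds}. By (2), the last expression has modulus at most $\theta\,O(\delta)\|\xi\|_*$. This is (1) for $\ell+1$.
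\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:delta}]
We estimate $z_\ell$ in two ways. Lemma~\ref{lem:replace}(2) with $B=1$ gives $z_\ell=\omega(R_\ell)^{k-1}+O(\delta)$. Together with Lemma~\ref{lem:sizes}, this yields
\[
z_0=1+O(\delta),\qquad z_{\ell+1}=e^{Cz_\ell}+O(\delta+k^{-1/2}).
\]
Since $z_\ell=O(1)$, induction on $\ell$ gives
\begin{equation}\label{eq:lower}
z_\ell=e^{x_\ell}+O(\delta+k^{-1/2}).
\end{equation}

On the other hand, $\Phi_\ell-1\in1^\perp$. For $k$ large in terms of $\ell$, the part of $1\otimes\xi_\ell$ of degree $d$ therefore has squared norm
\[
\binom{k-1}d\|\Phi_\ell-1\|^{2d}\le\frac{(x_\ell+1)^d}{d!}.
\]
By the Cauchy--Schwarz inequality and Theorem~\ref{thm:weights},
\begin{equation}\label{eq:upper}
|z_\ell|\le\sum_d\Big(w_d\frac{(x_\ell+1)^d}{d!}\Big)^{1/2}
\le\Big(\sum_d(2/3)^dw_d\Big)^{1/2}e^{3(x_\ell+1)/4}\le K'e^{3x_\ell/4}.
\end{equation}
Here $K'$ depends on $C$ but not on $\ell$.

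Since $x_\ell\to\infty$, we can fix $\ell$, depending only on $C$, such that $e^{x_\ell}\ge K'e^{3x_\ell/4}+1$. Then~\eqref{eq:lower} and~\eqref{eq:upper} give $1\le K''(\delta+k^{-1/2})$, where $K''\ge1$ depends only on $C$. So $\delta\ge1/(2K'')$ for all large $k$.
\end{proof}

\section{$H_{n,m}$: The two phases}\label{sec:main}

We now return to a fixed number of clauses. None of the constants in Sections~\ref{sec:Psi}--\ref{sec:recursion} depends on the $2$-design.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1) and Theorem~\ref{thm:dense}]
Let $G(m)=\EE\,E_0(H_{n,m})$. Adding a clause increases $E_0$ by an amount in $[0,1]$. So $G$ is nondecreasing and $1$-Lipschitz, and
\[
G(\lfloor\alpha_Cn\rfloor)=\rho_n\alpha_Cn2^{-k}+O(\sqrt n).
\]
Since $E_0(H+H')\ge E_0(H)+E_0(H')$, the function $G$ is also superadditive. For $\alpha\ge\alpha_C$ we conclude that
\begin{equation}\label{eq:mean}
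G(\lfloor\alpha n\rfloor)\ge\lfloor\alpha/\alpha_C\rfloor\,\alpha_C\cdot\rho\,n2^{-k}-o(n).
\end{equation}
Replacing one clause changes $E_0$ by at most $1$. By the bounded differences inequality, $E_0(H_{n,m})$ deviates from $G(m)$ by any fixed positive multiple of $n$ with probability $e^{-\Omega(n)}$.

For Theorem~\ref{thm:main}(1), take $C=(1+\eps)/e$. Then $\alpha\ge\alpha_C$, and so $\lfloor\alpha/\alpha_C\rfloor\alpha_C\ge\alpha/2$. Theorems~\ref{thm:limit} and~\ref{thm:delta} give $\rho\ge\delta_0^2/4$ for large $k$. By~\eqref{eq:mean}, the claim holds with $\gamma=\delta_0^2/16$.

For Theorem~\ref{thm:dense}, use Theorem~\ref{thm:limit} and~\eqref{eq:largeC} to choose $C$ such that $\rho\ge1-\eps/3$ for large $k$. Put $C_0=3C/\eps$. Then $\lfloor\alpha/\alpha_C\rfloor\alpha_C\ge(1-\eps/3)\alpha$, and the claim again follows from~\eqref{eq:mean}.
\end{proof}

It remains to treat the satisfiable phase. We use two known criteria.

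\begin{theorem}[{\cite{LLMSS}, as stated in~\cite{AKS}}]\label{thm:matching}
An instance is satisfiable if its clauses can be assigned to distinct qubits, each clause to a qubit on which it acts.
\end{theorem}

\begin{theorem}[Quantum local lemma~\cite{AKS}]\label{thm:qlll}
Let $\Pi_i$ be projectors of normalized trace $p_i$, each acting on a set of qubits. Write $j\sim i$ if $j\ne i$ and the two sets meet. If there are $y_i\in[0,1)$ with $p_i\le y_i\prod_{j\sim i}(1-y_j)$ for all $i$, then the kernels of the $\Pi_i$ have a nonzero vector in common.
\end{theorem}

As in~\cite{AKS}, we apply the first criterion near the qubits of high degree and the second everywhere else. To avoid losing a constant factor, we arrange that each remaining qubit lies in at most one clause joining the two regions.

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)]
By monotonicity, we may take $\alpha=(1-\eps)2^k/(ek^2)$. Let $k$ be large, and put
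\[
D=(1-\eps/2)\frac{2^k}{ek},\qquad\tau=2^{-k^2}.
\]
The degree of a qubit is binomial with mean at most $\alpha k$. By the Chernoff bound, it exceeds $D$ with probability $\exp(-\Omega_\eps(2^k/k))\le\tau/2$. By bounded differences, with probability $1-o(1)$ there are at most $\tau n$ qubits of degree greater than $D$.

Let $U$ be the set of these qubits. Enlarge it by the following steps for as long as one of them applies.
\begin{enumerate}
\item[(a)] If a clause not contained in $U$ has at least two qubits in $U$, add its qubits to $U$.
\item[(b)] If two clauses both meet $U$ and share a qubit outside $U$, add the qubits of both to $U$.
\end{enumerate}
Each step adds at most $2k$ qubits. It also increases the quantity
\[
(k-1)\,\#\{\text{clauses contained in }U\}-|U|
\]
by at least $1$. Suppose that $\lceil2\tau n\rceil$ steps occur. For large $n$, we then have a set of $s\le5k\tau n$ qubits that contains at least $r=\lceil(s+\tau n)/(k-1)\rceil$ clauses. Note that $s/k\le r\le7\tau n$. For a given $s$, such a set exists with probability at most
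\[
\binom ns\binom mr\Big(\frac sn\Big)^{kr}\le e^s(e\alpha k)^r\Big(\frac sn\Big)^{(k-1)r-s}
\le\big(e^{5k}\,2^{7k}\cdot5k\tau\big)^{\tau n}\le2^{-\tau n}.
\]
So with probability $1-o(1)$, the process stops with $|U|\le5k\tau n$.

If the clauses contained in $U$ cannot be assigned to distinct qubits, then Hall's theorem gives a set of $s\le5k\tau n$ qubits containing more than $s$ clauses. This has probability at most
\[
\sum_{1\le s\le5k\tau n}\binom ns\binom ms\Big(\frac sn\Big)^{ks}
\le\sum_{1\le s\le5k\tau n}\Big(e^2\alpha\Big(\frac sn\Big)^{k-2}\Big)^s
\le\sum_{1\le s\le5k\tau n}\Big(\frac sn\Big)^s=o(1).
\]
By Theorem~\ref{thm:matching}, we may therefore assume that some state of the qubits in $U$ satisfies all clauses contained in $U$.

Since (a) no longer applies, every other clause has at most one qubit in $U$. If it has one, write its vector as $|0\rangle\otimes c_0+|1\rangle\otimes c_1$ with respect to that qubit. Replace the clause by the projector onto the span of $c_0$ and $c_1$, acting on the other $k-1$ qubits. This is a stronger constraint, and its normalized trace is at most $4\cdot2^{-k}$. Since (b) no longer applies, each qubit outside $U$ lies in at most one replaced clause.

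We now have a family of projectors on the qubits outside $U$, whose normalized traces $p_i$ add up to at most $(D+3)2^{-k}$ at each qubit. Put $y_i=ep_i\le4e2^{-k}$. Then
\[
\sum_{j\sim i}y_j\le ek(D+3)2^{-k}=1-\eps/2+3ek2^{-k}.
\]
For large $k$ this implies $\prod_{j\sim i}(1-y_j)\ge1/e$. So Theorem~\ref{thm:qlll} provides a satisfying state outside $U$. The tensor product of the two states satisfies every clause.
\end{proof}

\section{Open Problems and New Directions}\label{sec:open}

We close with questions that our results leave open, beginning with the model studied here.

\subsection{Energy}
\begin{enumerate}
\item For a fixed $k$, is the energy extensive at every density above the satisfiability threshold? This is the remaining part of the conjecture of~\cite{LMSS}. Our bound on $k_0$ is far too large to say anything about $k=3$.
\item At density $C2^k/k^2$, does $E_0/(m2^{-k})$ converge as $n\to\infty$ and then $k\to\infty$? By Theorems~\ref{thm:main} and~\ref{thm:dense}, a limit would vanish for $C<1/e$, be positive for $C>1/e$, and tend to $1$ as $C\to\infty$. How does it behave near $C=1/e$?
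\end{enumerate}

\subsection{Algorithms}
\begin{enumerate}
\item Our proof compares the Gibbs states of neighboring instances, and it produces no certificate for a single instance. At what density can extensive energy be certified in polynomial time? For $k=3$, see~\cite{CX}.
\item For $C>1/e$, can a quantum algorithm efficiently prepare a state of nearly minimal energy?
\end{enumerate}

\subsection{Generalizations}
\begin{enumerate}
\item Random product vectors do not form a $2$-design, but the clauses they define still fail to commute. Does Theorem~\ref{thm:main} hold for them?
\item What are the corresponding statements for qudits and for clauses of higher rank? The most interesting regime is that of a rank growing with $k$.
\end{enumerate}

\appendix

\section{Miscellaneous Proofs}\label{sec:appendix}

\subsection{Proof of Proposition~\ref{prop:moments}}

\begin{proof}
Give $\fB$ the inner product $\cL(p^*q)$. Let $X$ be a generator, and let $K$ be the larger of the constants of $X$ and $X^*$. Applying the Cauchy--Schwarz inequality $j$ times gives
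\[
\cL(p^*p\,X^*X)\le\cL(p^*p)^{1-2^{-j}}\,\cL\big(p^*p\,(X^*X)^{2^j}\big)^{2^{-j}}.
\]
Letting $j\to\infty$ and using the product bound, we obtain $\|Xp\|\le K\|p\|$. So multiplication by the generators defines commuting bounded normal operators on the Hilbert space completion. They generate a separable commutative unital $C^*$-algebra, on which $\cL$ extends to a state. The Gelfand and Riesz representation theorems give the measure $\nu$. The image of $\fB$ is dense in the continuous functions, and hence in $L^2(\nu)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:tame}}

\begin{proof}
Let $\xi'\in V_J$ with $|J|=d$. Only the permutations that preserve $J$ contribute to $\|S\xi'\|^2=\langle\xi',S\xi'\rangle$. Hence $\|S\xi'\|^2\le\|\xi'\|^2/\binom jd$.

Now let $\xi=\zeta\otimes\zeta_2\otimes\cdots\otimes\zeta_j$, and split each factor along $\CC1\oplus1^\perp$. For a tame factor, the two parts have norms at most $1+M/k$ and $\sqrt{M/k}$. Treating the sets $J$ with $1\notin J$ and with $1\in J$ separately, the triangle inequality gives
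\[
\|(S\xi)_{(d)}\|\le e^M\binom jd^{-1/2}\bigg(|\langle1,\zeta\rangle|\binom{j-1}d\Big(\frac Mk\Big)^{d/2}+\|\zeta\|\binom{j-1}{d-1}\Big(\frac Mk\Big)^{(d-1)/2}\bigg).
\]
The second term is absent for $d=0$. We have $\binom{j-1}d\le\binom jd\le k^d/d!$ and $\binom{j-1}{d-1}=\frac dj\binom jd$. Since $j\ge k/2$, it follows that
\[
\|(S\xi)_{(d)}\|\le e^M\bigg(|\langle1,\zeta\rangle|\Big(\frac{M^d}{d!}\Big)^{1/2}+\frac{\|\zeta\|}{\sqrt k}\Big(\frac{2d\,M^{d-1}}{(d-1)!}\Big)^{1/2}\bigg).
\]
Multiply by $2^d$ and sum over $d$. Both series converge, and their sums depend only on $M$.
\end{proof}

\end{document}
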